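# TIME EVOLUTION OF THE SCATTERING DATA AND GLOBAL SOLUTIONS FOR A FOURTH-ORDER OPERATOR WITH ROUGH POTENTIALS

Claude

*Autonomous unpublished manuscript*

**Abstract**: The operator $D^4+DuD+v$ on the line is studied for arbitrary real potentials $u\in L^2$ and $v\in H^{-2}$. Scattering data are introduced for such potentials, their time evolution is determined, and the inverse problem for the evolved data is shown to be uniquely solvable at every time. It follows that the associated pair of nonlinear evolution equations is globally well posed in $L^2\times H^{-2}$, whatever the size, bound states, and singularities of the initial potentials. Well-posedness fails in $H^s\times H^{s-2}$ for every $s<0$.

**Mathematics Subject Classification (2020):** 37K15, 35Q53, 34L25

**Keywords:** Fourth-order operator, distributional potentials, evolution of scattering data, Gelfand–Dickey system, global well-posedness

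**Short title:** Time evolution for rough fourth-order operators

## 1. INTRODUCTION

The subject of this paper is the equation
$$f''''+(uf')'+vf=k^4f,\qquad x\in\mathbb R,\tag{1.1}$$
in which $q=(u,v)$ is an arbitrary real element of $X:=L^2(\mathbb R)\times H^{-2}(\mathbb R)$. Thus $v$ need not be a function, and no rate of decay is imposed. With $D=d/dx$, put
$$\mathcal L:=D^4+DuD+v,\qquad \mathcal A:=-8D^3-6uD-3u_x.$$
The Lax equation $\mathcal L_t=\mathcal A\mathcal L-\mathcal L\mathcal A$ is the Gelfand–Dickey system
$$\begin{cases}u_t=10u_{xxx}+6uu_x-24v_x,\\ v_t=3u_{xxxxx}+3uu_{xxx}+3u_xu_{xx}-6uv_x-8v_{xxx}.\end{cases}\tag{1.2}$$
In terms of $w:=v-u^2/4-u_{xx}/2$ it reads
$$u_t=-2u_{xxx}-6uu_x-24w_x,\qquad w_t=4w_{xxx}+6uw_x,\tag{1.3}$$
and it reduces to the KdV equation when $w=0$.

Iwasaki [6] developed the scattering theory of (1.1) for rapidly decaying potentials, and the reflectionless case was treated in [15]. Aktosun and Papanicolaou [1] derived the time evolution of the scattering and bound-state data. They assume that a solution of (1.2) is given and that it decays exponentially in $x$ at each time. For operators of any order with Schwartz coefficients, Beals, Deift, and Tomei [2] solved the generic inverse problem and constructed the flows. Deift and Zhou [4] extended that theory to arbitrary singularities.

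Outside the Schwartz class, much is known for KdV. It is globally well posed in $L^2$ [3] and in $H^{-1}$ [10], it has global solutions for smooth nondecaying data [13,14,18], and an inverse scattering transform for $L^2$ data is given in [20]. We know of no published global result for (1.2) with large data in a Sobolev space. One obstacle is that no coercive conservation law for the $X$-norm can be expected. Even for the linearization of (1.3), the $L^2$ norm of $u$ is unbounded in time whenever $w$ is a Schwartz function with nonzero integral.

Our main goal is to carry out the inverse scattering transform for every $q\in X$. We attach to $q$ scattering data that evolve by explicit exponential factors, and we prove that the inverse problem is always uniquely solvable (Theorem 4.1). We deduce that (1.2) is globally well posed in $X$ (Theorem 5.4) and that its solution is recovered from the evolved data (Theorem 5.5). The evolution laws of the scattering coefficients in [1] then hold with no hypothesis on the solution at later times. The space $X$ is optimal in the scale $H^s\times H^{s-2}$ (Example 7.2). As in [10], a rough solution means a limit of Schwartz solutions. Our bounds come from compactness and give no rate of growth in $t$.

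Several ideas are borrowed. Enclosing all singularities in a large disk and proving solvability by a vanishing lemma go back to [2,4]. Kotani [14] used Weyl functions on curves that approach the spectrum at a polynomial rate. The nonlocal $\bar\partial$-problem comes from [19], and $\bar\partial$-interpolation from [16]. Conserved quantities of low regularity were built from transmission coefficients in [11,12], and the use of equicontinuity follows [10]. The new ingredients are the vanishing lemma for potentials in $X$, the estimate (4.3) that controls low frequencies, and the functional of Lemma 5.1 that controls high frequencies.

In Section 2 we rewrite (1.1) as a first-order system and collect facts about Schwartz solutions. In Section 3 we define and estimate the scattering data. In Section 4 we evolve the data and solve the inverse problem. In Section 5 we construct the global solutions. Section 6 compares our formulas with those of [1], and Section 7 contains two examples.

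## 2. PRELIMINARIES

We write $\|\cdot\|$ for the norm of $L^2(\mathbb R)$, a hat for the unitary Fourier transform, and $P_M$ for the projection onto the frequencies $|\xi|\le M$. We set $\theta_\delta(x):=e^{-\delta|x|}$. All constants in this section are absolute. For $\kappa\ge1$ let
$$\sigma=\sigma_\kappa:=(D^2-\kappa^2)^{-1}v,\qquad \|q\|_\kappa^2:=\|u\|^2+\|\sigma_\kappa\|^2.\tag{2.1}$$
These are equivalent norms on $X$, and they decrease with $\kappa$.

As in [17], we use quasi-derivatives:
$$y_0=f,\qquad y_1=f',\qquad y_2=f''+\sigma f,\qquad y_3=y_2'+(u-2\sigma)f'.$$
Put $\lambda=k^4$. The identity $\sigma''f=(\sigma f)''-2(\sigma f')'+\sigma f''$ turns (1.1) into the system
$$\begin{aligned}&y_0'=y_1,\qquad y_1'=y_2-\sigma y_0,\qquad y_2'=y_3-(u-2\sigma)y_1,\\ &y_3'=(\lambda+\kappa^2\sigma+\sigma^2)y_0-\sigma y_2,\end{aligned}\tag{2.2}$$
whose coefficients are uniformly locally integrable. Let $\omega(y,\tilde y):=y_3\tilde y_0-y_2\tilde y_1+y_1\tilde y_2-y_0\tilde y_3$. Solutions with parameters $\lambda$ and $\tilde\lambda$ satisfy
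$$\omega(y,\tilde y)'=(\lambda-\tilde\lambda)y_0\tilde y_0.\tag{2.3}$$

For $k\ne0$ let $k_j:=i^jk$, $j=0,1,2,3$, and $e(k):=(1,k,k^2,k^3)^T$. Writing $y=\sum z_je(k_j)$, we get
$$z_j'=k_jz_j+\sum_lE_{jl}z_l,\qquad E_{jl}=-\frac{k_jk_lu+(k_j-k_l)^2\sigma-\kappa^2\sigma-\sigma^2}{4k_j^3}.\tag{2.4}$$
Let $E^{(1)}$ and $E^{(2)}$ be the linear and quadratic parts of $E$. For $|k|\ge\kappa$,
$$|E^{(1)}|\le C|k|^{-1}(|u|+|\sigma|),\qquad |E^{(2)}|\le C|k|^{-3}\sigma^2.\tag{2.5}$$
For $\operatorname{Re}\mu\ne0$, let $\mathcal G_\mu g$ be the bounded solution of $h'-\mu h=g$. It is the convolution of $g$ with a kernel bounded by $\theta_{|\operatorname{Re}\mu|}$.

**Lemma 2.1** *There is $\varepsilon_0>0$ with the following property. Let $I,J$ partition $\{0,1,2,3\}$. Assume that $|\operatorname{Re}(k_l-k_j)|\ge\delta>0$ for $l\in I$, $j\in J$, and that $\|\theta_\delta*|E|\|_\infty\le\varepsilon_0$. Then there is exactly one continuous matrix $H(x)$ with $|H|\le1$ such that (2.4) preserves the relation $z_J=Hz_I$. It is analytic in $k$, is continuous in $q$ for the supremum norm, and satisfies $|H|\le C\theta_\delta*|E|$. If $I=\{0\}$, every solution with $e^{-kx}z$ bounded satisfies $z_J=Hz_0$.*

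PROOF: The relation is preserved exactly when $H$ solves a Riccati equation. For bounded $H$ that equation is equivalent to
$$H=\mathcal G\,[E_{JI}+E_{JJ}H-HE_{II}-HE_{IJ}H],\tag{2.6}$$
where $\mathcal G$ acts on the $(j,l)$ entry as $\mathcal G_{k_j-k_l}$. For small $\varepsilon_0$ the right side is a contraction of the unit ball, which gives the assertions about $H$. For the last statement, $g:=e^{-kx}(z_J-Hz_0)$ is a bounded solution of $g=\mathcal G[(E_{JJ}-HE_{0J})g]$, so it vanishes. ∎

When $I=\{0\}$, the distinguished solutions satisfy $z_0'=(k+\rho)z_0$ and $f'/f=p$, where
$$\rho:=E_{00}+\sum_{j\ge1}E_{0j}H_j,\qquad p:=k+\frac{\sum_{j\ge1}(k_j-k)H_j}{1+\sum_{j\ge1}H_j}.\tag{2.7}$$
In this case we put $H_j^{(1)}:=\mathcal G_{k_j-k}E^{(1)}_{j0}$. We denote by $\Gamma$ the ray $\arg k=3\pi/8$.

**Lemma 2.2** *There is $\varepsilon_1>0$ such that the following holds. Let $k\in\Gamma$, $|k|\ge\kappa$, and $\|q\|_\kappa,\|\tilde q\|_\kappa\le\varepsilon|k|^{3/2}$ with $\varepsilon\le\varepsilon_1$. Then Lemma 2.1 applies with $I=\{0\}$, and*
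$$\|H\|_\infty+|k|^{1/2}\|H\|\le C\varepsilon,\qquad |k|^{1/2}\|H-H^{(1)}\|\le C\varepsilon^2.\tag{2.8}$$
*Moreover $p=k+p^{(1)}+N(q)$, where $N(0)=0$ and*
$$\widehat{p^{(1)}}=-\frac{\hat v+k(k+i\xi)\hat u}{\prod_{j\ge1}(k-k_j+i\xi)},\qquad \|N(q)-N(\tilde q)\|\le \frac{C\varepsilon}{|k|}\|q-\tilde q\|_\kappa.\tag{2.9}$$

PROOF: We may take $\delta=c|k|$. By (2.5), $\|E^{(1)}\|\le C\varepsilon|k|^{1/2}$ and $\|E^{(2)}\|_{L^1}\le C\varepsilon^2$. Young's inequality in (2.6) gives (2.8). Subtracting the equations for $q$ and $\tilde q$ gives the same bounds for differences, with one factor $\varepsilon$ replaced by $|k|^{-3/2}\|q-\tilde q\|_\kappa$. Now use (2.7) with $p^{(1)}:=\sum(k_j-k)H_j^{(1)}$. The formula for $\widehat{p^{(1)}}$ is a partial fraction expansion in the variable $k+i\xi$. ∎

**Lemma 2.3** *Real Schwartz data determine a unique maximal Schwartz solution of (1.2). That solution cannot cease to exist at a finite time while $\|u\|$ stays bounded.*

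PROOF: With $\mathcal J:=(1-D^2)^{-1}$ and $\tilde u:=u-4\mathcal Jw$, the first equation in (1.3) becomes
$$\tilde u_t+2\tilde u_{xxx}+6u\tilde u_x=-24(1+u)\mathcal Jw_x-24\mathcal J(uw_x).$$
The system for $(\tilde u,w)$ is therefore diagonal up to terms that lose no derivatives, and the energy method for KdV [7] applies. It gives a unique local solution, whose polynomially weighted Sobolev norms remain finite as long as $\|u\|_{H^2}+\|w\|_{H^2}$ does.

Differentiation and integration by parts show that
$$\int\Big[(u_{xx}+4w)^2+32w^2-5uu_x^2+12u^2w+\tfrac54u^4\Big]dx$$
is conserved. We have $\int uu_x^2=-\frac12\int u^2u_{xx}$ and $\int u^4\le C\|u\|^{7/2}\|u_{xx}\|^{1/2}$. Hence a bound on $\|u\|$ gives a bound on $\|u\|_{H^2}$. The second equation in (1.3) then yields $\big|\frac d{dt}\|w\|_{H^2}^2\big|\le C\|u\|_{H^2}\|w\|_{H^2}^2$. ∎

For a Schwartz solution of (1.2) the equations
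$$\mathcal Lf=\lambda f,\qquad f_t=\mathcal Af\tag{2.10}$$
are compatible. Their solutions satisfy $y(x,t)=\mathcal T(\lambda,x,t)y(x,0)$, where $\mathcal T$ solves a linear differential equation in $t$. The matrix $\mathcal T$ is entire in $\lambda$ and bounded in $x$, and $\mathcal T(k^4,x,t)e(k)\to e^{-8k^3t}e(k)$ as $x\to\pm\infty$.

If $q$ is Schwartz and Lemma 2.1 applies with $I=\{0\}$, we define
$$\varphi(k,x):=e^{kx-\int_x^\infty\rho}\Big(1+\sum_{j\ge1}H_j\Big),\qquad \alpha(k):=\int_{\mathbb R}\rho\,dx.\tag{2.11}$$
By Lemma 2.1, $\varphi$ is the only solution for which $e^{-kx}y$ is bounded and tends to $e(k)$ at $+\infty$. In particular $\varphi$ and $p$ do not depend on $\kappa$. The limit of $e^{-kx}y$ at $-\infty$ is $e^{-\alpha}e(k)$. The properties of $\mathcal T$ now give the following form of Theorem 4.1 of [1].

**Lemma 2.4** *If Lemma 2.1 applies with $I=\{0\}$ to a Schwartz solution at the times $0$ and $t$, then (2.10) carries $\varphi(k,x,0)$ to $e^{-8k^3t}\varphi(k,x,t)$. If it applies throughout a time interval, then $\alpha(k)$ is constant there.*

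## 3. SCATTERING DATA

Fix a compact set $\mathcal B\subset X$ and take $\kappa=1$. Constants and $o(\cdot)$ symbols in this section are uniform in $q\in\mathcal B$ and $x\in\mathbb R$.

The function $d(k):=\min_{j\ge1}|\operatorname{Re}(k-k_j)|$ is comparable to the distance from $k$ to the set $\Sigma$ formed by the six rays $\arg k=\pm\pi/4,\pm\pi/2,\pm3\pi/4$. In a narrow sector about each ray the minimum is attained at a single root, which we call $k^\dagger$. We have
$$k^{\dagger\dagger}=k,\qquad d(k^\dagger)=d(k),\qquad |k^\dagger-\bar k|\le Cd(k).$$

Split $u$ and $\sigma$ into an integrable part and a part with small $L^2$ norm. Then (2.5) gives
$$\|\theta_\delta*|E|\|_\infty=o(1),\qquad |k|\to\infty,\quad \delta\ge(2|k|)^{-2}.\tag{3.1}$$
Fix a sufficiently large $R$. For $|k|\ge R$ and $d(k)\ge|k|^{-2}$, Lemma 2.1 with $I=\{0\}$ defines
$$Y(k,x):=e(k)+\sum_{j\ge1}H_j(k,x)e(k_j).\tag{3.2}$$

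Near the thin strips $S:=\{|k|\ge R:\ d(k)\le2|k|^{-2}\}$, we apply Lemma 2.1 with $I$ corresponding to the pair $k,k^\dagger$. This gives an invariant plane that is analytic across $\Sigma$. Let $\tilde Y(k,x)$ be the vector of that plane with coordinates $1$ along $e(k)$ and $0$ along $e(k^\dagger)$. By uniqueness in Lemma 2.1, the plane is spanned by $Y(k)$ and $Y(k^\dagger)$ wherever these are defined. Hence
$$Y(k)=\tilde Y(k)+h(k)\tilde Y(k^\dagger),\tag{3.3}$$
where $h$ is the component of $H$ along $e(k^\dagger)$.

Choose a smooth $\chi_0$ with values in $[0,1]$ that equals $0$ on $[0,1]$ and $1$ on $[2,\infty)$. Let $\chi(k):=\chi_0(|k|^2d(k))$. Put $Y_\infty:=\tilde Y(k)+\chi h\tilde Y(k^\dagger)$ in $S$ and $Y_\infty:=Y$ outside $S$, and define
$$\Psi(k,x):=e(k)+\chi_0(|k|/R)\,[Y_\infty(k,x)-e(k)].\tag{3.4}$$
This vector is smooth in $k\in\mathbb C$. For $k\ne0$ the four vectors $\Psi(k_j,x)$ form a basis, because their matrix in the basis $e(k_j)$ is close to the identity. We define the **scattering data** $r_0,\dots,r_3$ of $q$ by
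$$\frac{\partial\Psi}{\partial\bar k}(k,x)=\sum_{j=0}^3r_j(k,x)\Psi(k_j,x).\tag{3.5}$$

The data depend on the choice of $R$ and $\chi_0$, and they vanish for $|k|\le R$. For $|k|\ge2R$ they are supported in $S$. There only $r_0$ and the coefficient $r_\dagger$ of $\Psi(k^\dagger)$ are nonzero, and
$$r_\dagger=\frac{h(k)\,\partial\chi/\partial\bar k}{1-\chi^2h(k)h(k^\dagger)},\qquad r_0=-\chi h(k^\dagger)r_\dagger.\tag{3.6}$$
Thus the strips carry the analogs of the reflection and connection coefficients. The annulus $R\le|k|\le2R$ carries all information from small $k$, including bound states, singularities, and the point $k=0$.

**Lemma 3.1** *Let $r:=\sum|r_j|$, let $dA$ be area measure in $k$, and let $K=2^nR$ with $n\ge1$.*

*(a) We have $\iint r\,dA\le C$, and $\sup_{\zeta\in\mathbb C}\iint_{|k|\ge K}r\,|k-\zeta|^{-1}dA=o(1)$ as $K\to\infty$.*

*(b) The function $x\mapsto\iint_{K\le|k|\le2K}r\,dA$ has $L^2$ norm $o(K^{1/2})$.*

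*(c) For $|k|\le K$, the $r_j$ are continuous in $(q,x)$ uniformly in $k$, and $r\le C_K\,\theta_{K^{-2}}*(|u|+|\sigma|+\sigma^2)$.*

PROOF: Part (c) follows from Lemma 2.1, because $\partial\Psi/\partial\bar k$ involves only values of the matrices $H$ and derivatives of the cutoffs.

Let $S_K$ be the set where $K\le|k|\le2K$ and $1\le|k|^2d(k)\le2$. Let $\|\cdot\|_{(K)}$ be the norm of $L^2(S_K,K^2dA)$; this measure has mass $O(K)$. By (3.6), $r\le CK^2|H|$ on $S_K$, and $r=0$ in the rest of the annulus $K\le|k|\le2K$. We claim that $\mathcal N(x):=\|H(\cdot,x)\|_{(K)}$ satisfies
$$\|\mathcal N\|_\infty=o(K^{-1}),\qquad \|\mathcal N\|=o(1).\tag{3.7}$$

For $g\in L^2$ and $\mu=k_j-k$ with $j\ge1$, we have
$$\sup_x\|\mathcal G_\mu g\|_{(K)}\le C\|g\|,\qquad \big\|\,\|\mathcal G_\mu g\|_{(K)}\big\|\le CK\|g\|.\tag{3.8}$$
If $k_j\ne k^\dagger$, this follows from Young's inequality, since $|\operatorname{Re}\mu|\ge cK$. If $k_j=k^\dagger$, then $\mu$ is a fixed multiple of $k$ on each component of $S_K$, and $|\operatorname{Re}\mu|$ is comparable to $K^{-2}$. For fixed $x$ and $\operatorname{Re}\mu$, the function $\operatorname{Im}\mu\mapsto\mathcal G_\mu g(x)$ is a Fourier integral of a function dominated by a translate of $|g|$. Plancherel's theorem gives the first bound. The second follows from Plancherel's theorem in $x$ and the inequality $\iint_{S_K}K^2|i\xi-\mu|^{-2}dA\le CK^2$.

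For $g\in H^1$, the identity $\mathcal G_\mu g=\mu^{-1}(\mathcal G_\mu g'-g)$ improves both bounds by a factor $K^{-1/2}$. By density, the right sides of (3.8) can be replaced by $o(1)$ and $o(K)$, uniformly for $g$ in a compact subset of $L^2$. The entries of $E^{(1)}$ are combinations of $u$ and $\sigma$ with coefficients $O(1/K)$, so (3.7) holds for $H^{(1)}$.

Now let $\theta:=\theta_{(2K)^{-2}}$ and $E_K:=K^{-1}(|u|+|\sigma|)+K^{-3}\sigma^2$. Equation (2.6) and Minkowski's inequality give
$$\mathcal N\le\|H^{(1)}\|_{(K)}+C\,\theta*\big(K^{-5/2}\sigma^2+E_K\mathcal N\big).$$
As in (3.1), $\|\theta*E_K\|_\infty=o(1)$. The last term can thus be absorbed in the supremum norm, which proves the first half of (3.7). Since $\|\theta\|_{L^1}\le CK^2$ and $\|\theta\|\le CK$, the convolution has $L^2$ norm at most $CK^{-3/2}+CK\|\mathcal N\|_\infty=o(1)$. This proves the second half.

The Schwarz inequality gives $\iint_{S_K}r\,dA\le CK^{1/2}\mathcal N$. This implies (b) and the first bound in (a). It also shows that an annulus with $K$ not comparable to $|\zeta|$ contributes $O(K^{-3/2})$ to the second integral in (a). In each of the boundedly many remaining annuli, the part $|k-\zeta|\le K^{-2}$ contributes at most $C\sup|H|=o(1)$. The rest contributes at most
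$$C\mathcal N\Big(\iint_{S_K,\ |k-\zeta|>K^{-2}}\frac{K^2\,dA}{|k-\zeta|^2}\Big)^{1/2}\le CK\mathcal N=o(1).\qquad∎$$

## 4. TIME EVOLUTION OF THE DATA AND THE INVERSE PROBLEM

Fix $\tau>0$ and let $|t|\le\tau$. Constants may now depend on $\tau$ as well. The **evolved scattering data** are
$$r_j(k,x,t):=r_j(k,x)\,e^{8(k^3-k_j^3)t}.\tag{4.1}$$
The exponential is bounded on the support of $r_j$, because $|\operatorname{Re}(k^3-k^{\dagger3})|\le C|k|^2d(k)\le C$ in $S$. The inverse problem is the linear equation
$$F(k)=1+(\mathcal KF)(k),\qquad (\mathcal KF)(k):=\frac1\pi\iint\sum_{j=0}^3r_j(\zeta,x,t)F(i^j\zeta)\,\frac{dA(\zeta)}{k-\zeta}.\tag{4.2}$$

**Theorem 4.1** *For all $q\in\mathcal B$, $x\in\mathbb R$, and $|t|\le\tau$, equation (4.2) has a unique bounded continuous solution $F(k,x,t)$, and $|F|\le C$. In the supremum norm with respect to $k$, the solution is continuous in $(q,x,t)$ and tends to $1$ uniformly as $|x|\to\infty$.*

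PROOF: If the integration in (4.2) is restricted to $|\zeta|\le K$, the operator maps the unit ball to an equicontinuous family that is $O(1/|k|)$ at infinity. It is therefore compact. By Lemma 3.1(a), these operators converge to $\mathcal K$ in norm. Hence $\mathcal K$ is compact, and its range consists of functions vanishing at infinity. By Lemma 3.1(c), $\mathcal K$ is norm continuous on the compact set $\mathcal B\times[-\infty,\infty]\times[-\tau,\tau]$, with $\mathcal K=0$ at $x=\pm\infty$. It thus suffices to show that $\Phi=\mathcal K\Phi$ implies $\Phi=0$. We fix $q,x,t$ and proceed in four steps.

(i) *An entire function.* The function $e^{-8k^3t}\Phi(k)$ satisfies the same equation (3.5) as $\Psi$. Define a row vector $a$ by
$$a\,\Psi(k_j,x)=e^{-8k_j^3t}\Phi(k_j),\qquad j=0,1,2,3.$$
Then $a$ is analytic for $k\ne0$ and invariant under $k\mapsto ik$. For $|k|<R$ we have $\Psi=e(k)$ and $\Phi$ is analytic, so $a$ can be read off from a Taylor series. Hence $a$ is an entire function of $\lambda$, bounded by $C\exp(C|\lambda|^{3/4})$. Define the entire vector $b(\lambda)$ by $a(\lambda)y=\omega(b(\lambda),y)$. We must show that $b=0$.

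(ii) *A Herglotz function.* For $\lambda\notin[0,\infty)$, two of the roots $k_j$ have negative real part and two have positive real part. Apply Lemma 2.1 to this splitting, with $E$ restricted to a distant half line. Note that $\int_x^{x'}|E|=o(|x'|)$ as $|x'|\to\infty$. It follows that the solutions tending to zero at $+\infty$ form a plane, analytic in $\lambda$, and that they satisfy
$$\limsup_{x'\to+\infty}\frac{\log|y(x')|}{x'}\le-\min_j|\operatorname{Re}k_j|.$$
The analogous statement holds at $-\infty$. Let $V_\pm(\lambda)$ be the values of these planes at $x$. By (2.3), $\omega$ vanishes on each of them, and they are complementary for nonreal $\lambda$.

Write $y=y^++y^-$ accordingly, and define a matrix $G(\lambda)$ by $\tilde y^TGy=\omega(y^--y^+,\tilde y)$. It is symmetric, and $G(\bar\lambda)=\overline{G(\lambda)}$. If $f^\pm$ are the solutions with values $y^\pm$ at $x$, then (2.3) gives
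$$\operatorname{Im}(\bar y^TGy)=2\operatorname{Im}\lambda\,\Big(\int_{-\infty}^x|f^-|^2+\int_x^\infty|f^+|^2\Big).$$
So $G$ is a matrix Herglotz function. By the Nevanlinna representation [5], there are constant matrices $G_0,G_1$ and a finite nonnegative matrix measure $\nu$ such that
$$G(\lambda)=G_0+G_1\lambda+\int\frac{1+s\lambda}{s-\lambda}\,d\nu(s).$$
For real $\lambda<-R^4$, Lemma 2.1 applies on the whole line and shows that $V_\pm$ are complementary. Hence $G$ is analytic and real there, and $\nu$ is supported in $[-R^4,\infty)$.

(iii) *Positivity.* Let $\Theta(\lambda):=\overline{b(\bar\lambda)}^{\,T}G(\lambda)b(\lambda)$. Consider large $\lambda$ with $\pi/4\le|\arg\lambda|\le\pi/2$. All the $k_j$ and $\bar k_j$ are then at distance at least $c|k|$ from the support of the data. By Lemma 3.1(a), $\Phi=O(1/|k|)$ at these points, and also $\Psi=Y$ there.

The solution through $Y(k_j,x)$ has size $\exp(x'\operatorname{Re}k_j+o(|x'|))$, and $\omega$ is constant along pairs of solutions. Hence $\omega(Y(k_j),Y(k_l))=0$ unless $k_l=-k_j$. Moreover $W_j:=\omega(Y(k_j),Y(-k_j))=4k_j^3(1+o(1))$. Expanding $b$ in the basis $Y(k_j)$ and using $Y(\bar k)=\overline{Y(k)}$, we find that the factors depending on $t$ cancel:
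$$\Theta(\lambda)=-\sum_j\operatorname{sgn}(\operatorname{Re}k_j)\,\frac{\Phi(-k_j)\overline{\Phi(\bar k_j)}}{W_j}=O(|\lambda|^{-5/4}).$$
In the region $\operatorname{Re}\lambda\le0$, $|\lambda|\ge2R^4$, the function $\Theta$ is analytic and of order at most $3/4$. By the Phragmén–Lindelöf principle, the bound extends to all large $\lambda$ with $|\arg\lambda|\ge\pi/4$.

Let $\mathcal C_M$ consist of the arc $|\lambda|=M$, $|\arg\lambda|\ge\pi/4$, and the half lines $\arg\lambda=\pm\pi/4$, $|\lambda|\ge M$. Since $b$ has order less than one, the theorems of Fubini and Cauchy give
$$\int e^{-s/M}(1+s^2)\,\overline{b(s)}^{\,T}d\nu(s)\,b(s)=\frac1{2\pi}\Big|\int_{\mathcal C_M}e^{-\lambda/M}\Theta(\lambda)\,d\lambda\Big|\le CM^{-1/4}.$$
Letting $M\to\infty$, we obtain $d\nu(s)\,b(s)=0$. In the integral representing $G(\lambda)b(\lambda)$, we may therefore replace $b(\lambda)$ by $b(\lambda)-b(s)$ on any bounded $s$-interval. It follows that $Gb$ is entire. Hence the components $b^\pm(\lambda)\in V_\pm(\lambda)$ are entire.

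(iv) *Subharmonicity.* Let $y(\lambda,x')$ solve (2.2) with $y(\lambda,x)=b^+(\lambda)$, and fix $\lambda_0$. The function $\log|y(\lambda,x')|$ is subharmonic in $\lambda$. On the circle $|\lambda-\lambda_0|=M$ it is at most $C_M(1+x'-x)$ for $x'\ge x$, by Gronwall's inequality. The sub-mean-value inequality, Fatou's lemma, and the decay rate in (ii) give, for all large $M$,
$$\limsup_{x'\to+\infty}\frac{\log|y(\lambda_0,x')|}{x'}\le-cM^{1/4}.$$
By Gronwall's inequality again, a nonzero solution cannot decay faster than every exponential. Thus $b^+(\lambda_0)=0$. In the same way $b^-=0$, and hence $\Phi=0$. ∎

**Corollary 4.2** *As $k\to\infty$ along $\Gamma$, uniformly in $q\in\mathcal B$ and $|t|\le\tau$,*
$$\|F(k,\cdot,t)-1\|_\infty\le C|k|^{-1},\qquad \|F(k,\cdot,t)-1\|=o(|k|^{-1/2}).\tag{4.3}$$
*For fixed large $k\in\Gamma$, the function $F(k,\cdot,t)-1\in L^2$ depends continuously on $(q,t)$.*

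PROOF: The support of the data stays away from $k$. So (4.2) and Theorem 4.1 give
$$|F(k,x,t)-1|\le C\iint\frac{r(\zeta,x)}{|k|+|\zeta|}\,dA(\zeta).$$
Lemma 3.1(a) yields the first bound. By parts (b) and (c), the $L^2$ norm is at most
$$\frac C{|k|}+\sum_K\frac{o(K^{1/2})}{K+|k|}=o(|k|^{-1/2}).$$
The same two parts show that the $L^2$ norm over $|x|>x_0$ tends to zero uniformly as $x_0\to\infty$. Together with Theorem 4.1, this gives the continuity. ∎

The next theorem shows that (4.1) is the evolution induced by (1.2). Here and below, $\rho(k,x,0)$ is computed from $q(0)$ with $\kappa=1$.

**Theorem 4.3** *Let $q(t)$ be a Schwartz solution with $q(0)\in\mathcal B$, and let $a$ be the first row of $\mathcal T$. Then the solution of (4.2) is*
$$F(k,x,t)=e^{8k^3t}a(k^4,x,t)\Psi(k,x).\tag{4.4}$$
*If $k\in\Gamma$, $|k|\ge2R$, and Lemma 2.1 applies to $q(t)$ with $I=\{0\}$ for some $\kappa$, then*
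$$p(k,x,t)=k+\rho(k,x,0)+\partial_x\log F(k,x,t).\tag{4.5}$$

PROOF: Call the right side of (4.4) $F_1$. By (3.5), $F_1$ is smooth in $k$ and satisfies $\partial F_1/\partial\bar k=\sum r_j(k,x,t)F_1(k_j)$. If $F_1\to1$ as $k\to\infty$, then $F_1-1-\mathcal KF_1$ is entire and vanishes at infinity, so $F_1=F$.

Whenever Lemma 2.1 applies with $I=\{0\}$ at the times $0$ and $t$, Lemma 2.4 gives
$$e^{8k^3t}a\,Y(k,x)=\varphi(k,x,t)\exp\Big(-kx+\int_x^\infty\rho(k,x',0)\,dx'\Big).\tag{4.6}$$
For Schwartz potentials $\|E\|_{L^1}=O(1/|k|)$. So Lemma 2.1 applies for all large $k\notin\Sigma$, however small $d(k)$ is, with $H$ and $\|\rho\|_{L^1}$ of size $O(1/|k|)$. The right side of (4.6) is then $1+O(1/|k|)$.

This shows that $F_1\to1$ outside $S$. In $S\setminus\Sigma$, formula (3.3) gives
$$\Psi(k)=(1+O(1/|k|))\,Y(k)+O(1/|k|)\,Y(k^\dagger).$$
Since $e^{8(k^3-k^{\dagger3})t}$ is bounded there, we again get $F_1=1+O(1/|k|)$. On $\Sigma$ the same bound follows by continuity. This proves (4.4), and logarithmic differentiation of (4.6) gives (4.5). ∎

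## 5. GLOBAL SOLUTIONS

We first control the high frequencies by a conserved quantity. For Schwartz $q$ with $\|q\|_\kappa\le\varepsilon_1\kappa^{3/2}$, define
$$Q_\kappa:=-\frac{256}\pi\int_\kappa^\infty\operatorname{Im}\Big[k^3\alpha(k)+\frac{k^2}4\int u\,dx\Big]\frac{ds}s,\qquad k=se^{3\pi i/8}.$$
The first equation in (1.2) conserves $\int u\,dx$. By Lemma 2.4, $Q_\kappa$ is therefore conserved as long as the smallness condition holds.

**Lemma 5.1** *With $\sigma=\sigma_\kappa$ and an absolute constant $C$,*
$$\Big|Q_\kappa-\int_{|\xi|>\kappa}\big(3|\hat u-4\hat\sigma|^2+2|\hat u-2\hat\sigma|^2\big)d\xi\Big|\le C\mathcal E_\kappa+C\kappa^{-3/2}\|q\|_\kappa^3,\tag{5.1}$$
*where*
$$\mathcal E_\kappa:=\int\Big[\min\Big\{\frac{|\xi|}\kappa,\frac\kappa{|\xi|}\Big\}|\hat u|^2+\frac\kappa{\kappa+|\xi|}\,|\hat\sigma|\,(|\hat u|+|\hat\sigma|)\Big]d\xi.$$

PROOF: By (2.7) and (2.8),
$$\alpha=\int E_{00}\,dx+\sum_{j\ge1}\int E^{(1)}_{0j}H_j^{(1)}\,dx+O\big(s^{-9/2}\|q\|_\kappa^3\big).$$
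Here $k^3\int E_{00}=-\frac{k^2}4\int u-\frac14\int(v-\sigma^2)$. The last integral is real, so $E_{00}$ does not contribute to $Q_\kappa$.

Put $g_2:=u-4\sigma$ and $g_1=g_3:=u-2\sigma$. If the terms $\kappa^2\sigma$ in (2.4) are omitted, the $j$th quadratic term equals
$$\frac{i^{-j}}{16k^2}\int\frac{|\hat g_j|^2}{k-k_j+i\xi}\,d\xi.$$
After summing over $j$ and symmetrizing in $\xi$, the contribution to $k^3\alpha$ is
$$-\frac18\int\Big[\frac{k^2}{4k^2+\xi^2}\,|\hat g_2|^2+\frac{k^2(\xi^2-2k^2)}{4k^4+\xi^4}\,|\hat g_1|^2\Big]d\xi.\tag{5.2}$$
The omitted terms contribute at most $C\int\kappa^2s^{-1}(s+|\xi|)^{-1}|\hat\sigma|(|\hat u|+|\hat\sigma|)\,d\xi$. After integration in $ds/s$, this is bounded by $C\mathcal E_\kappa$.

The imaginary parts of both multipliers in (5.2) are $O(s^2\xi^2/(s^4+\xi^4))$. Their integrals over $0<s<\infty$ against $ds/s$ are computed by the substitution $m=k^2/\xi^2$. Along the ray $\arg m=3\pi/4$ we find
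$$\operatorname{Im}\int\frac{dm}{2(1+4m)}=\frac{3\pi}{32},\qquad \operatorname{Im}\int\frac{(1-2m)\,dm}{2(1+4m^2)}=\frac\pi{16}.$$
The integrals over $s>\kappa$ differ from these constants times the indicator function of $|\xi|>\kappa$ by $O(\min\{\xi^2/\kappa^2,\kappa^2/\xi^2\})$. Integrating the cubic remainder in $s$ completes the proof. ∎

The quadratic form in (5.1) is positive definite in $(\hat u,\hat\sigma)$. The low frequencies are controlled instead by the function $p$.

**Lemma 5.2** *Let $\Lambda\ge1$ and $\|q\|_\kappa,\|\tilde q\|_\kappa\le\varepsilon\kappa^{3/2}$ with $\varepsilon\le\varepsilon_1$. Then*
$$\|P_{\Lambda\kappa}(q-\tilde q)\|_\kappa\le C_\Lambda\,\kappa\sum_k\|P_{\Lambda\kappa}(p(k,\cdot)-\tilde p(k,\cdot))\|+C_\Lambda\,\varepsilon\|q-\tilde q\|_\kappa,$$
*where the sum runs over the two points of $\Gamma$ with moduli $\kappa$ and $2\kappa$.*

PROOF: The numerators in (2.9) at $2k$ and at $k$ differ by $k(3k+i\xi)\hat u$, and $|3k+i\xi|\ge c\kappa$. Solving first for $\hat u$ and then for $\hat v$, we get $|\hat u|+|\hat\sigma|\le C_\Lambda\kappa\sum_k|\widehat{p^{(1)}}|$ for $|\xi|\le\Lambda\kappa$. Apply this to $q-\tilde q$ and use the bound for $N$ in (2.9). ∎

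**Proposition 5.3** *Every Schwartz solution with $q(0)\in\mathcal B$ exists for $|t|\le\tau$. Uniformly over these solutions and times,*
$$\|q(t)\|_1\le C,\qquad \lim_{M\to\infty}\|(1-P_M)q(t)\|_1=0.\tag{5.3}$$

PROOF: Let $m(t):=\kappa^{-3/2}\|q(t)\|_\kappa$, and let $o(1)$ refer to $\kappa\to\infty$. Then $m(0)=o(1)$. Consider a time interval, starting at $0$ and contained in $[-\tau,\tau]$, on which the solution exists and $m\le\varepsilon_1$.

Lemma 5.1 at time $0$ gives $|Q_\kappa|\le C$. We also have
$$\mathcal E_\kappa\le C_0\|P_{\Lambda\kappa}q\|_\kappa^2+C_0\Lambda^{-1}\|q\|_\kappa^2,$$
where $C_0$ denotes absolute constants. With a sufficiently large absolute $\Lambda$, Lemma 5.1 at time $t$ therefore gives
$$m(t)^2\le o(1)+C_0\kappa^{-3}\|P_{\Lambda\kappa}q(t)\|_\kappa^2+C_0m(t)^3.$$

Next let $k\in\Gamma$ have modulus $\kappa$ or $2\kappa$. By (2.5) and (2.7), $\|P_{\Lambda\kappa}\rho(k,\cdot,0)\|\le C/\kappa$. Hence (4.3) and (4.5) give
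$$\|P_{\Lambda\kappa}(p(k,\cdot,t)-k)\|\le C\kappa^{-1}+\Lambda\kappa\|\log F(k,\cdot,t)\|=o(\kappa^{1/2}).$$
Lemma 5.2 with $\tilde q=0$ now yields $\kappa^{-3/2}\|P_{\Lambda\kappa}q(t)\|_\kappa\le o(1)+C_0m(t)^2$. Combining the two estimates, we obtain
$$m(t)^2\le o(1)+C_0m(t)^3.$$
Choose $\varepsilon\le\varepsilon_1$ with $C_0\varepsilon\le1/2$. If $\kappa$ is fixed sufficiently large, then $m\le\varepsilon$ on the interval implies $m\le\varepsilon/2$ there. By continuity, $m\le\varepsilon/2$ as long as the solution exists in $[-\tau,\tau]$. Lemma 2.3 shows that it exists throughout, and the first assertion in (5.3) follows.

We may now apply Lemma 5.1 at the times $0$ and $t$ for every large $\kappa$. On $|\xi|>\kappa$ the functions $|\hat\sigma_\kappa|$ and $|\hat\sigma_1|$ are comparable. Thus
$$\|(1-P_\kappa)q(t)\|_1^2\le C\|(1-P_\kappa)q(0)\|_1^2+C\mathcal E_\kappa(0)+C\mathcal E_\kappa(t)+C\kappa^{-3/2}.$$
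Since $\hat\sigma_\kappa=(1+\xi^2)(\kappa^2+\xi^2)^{-1}\hat\sigma_1$, we have
$$\mathcal E_\kappa\le C\int\min\Big\{\frac{1+|\xi|}\kappa,\frac\kappa{1+|\xi|}\Big\}\big(|\hat u|^2+|\hat\sigma_1|^2\big)\,d\xi.$$
The sum of $\mathcal E_\kappa$ over dyadic $\kappa$ is therefore bounded. Averaging over the dyadic $\kappa\in[M^{1/2},M]$ gives
$$\|(1-P_M)q(t)\|_1^2\le C\|(1-P_{M^{1/2}})q(0)\|_1^2+C/\log M.$$
The right side tends to zero uniformly because $\mathcal B$ is compact. ∎

**Theorem 5.4** *The system (1.2) is globally well posed in $X=L^2\times H^{-2}$. More precisely, its real Schwartz solutions exist for all $t\in\mathbb R$, and for each $\tau>0$ the map $q(0)\mapsto q(\cdot)$ extends uniquely to a continuous map from $X$ to $C([-\tau,\tau];X)$. The extended flow is a one-parameter group.*

PROOF: Global existence follows from Proposition 5.3. Let $q_n$ be Schwartz solutions whose initial values converge in $X$. Let $\mathcal B$ consist of these initial values and their limit. For a large $\kappa_0$ put
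$$\Delta:=\limsup_{n,n'\to\infty}\ \sup_{|t|\le\tau}\|q_n(t)-q_{n'}(t)\|_{\kappa_0},$$
which is finite by (5.3). We show that $\Delta=0$.

Fix $\kappa=2^j\kappa_0$ with $j\ge0$, and let $k\in\Gamma$ have modulus $\kappa$ or $2\kappa$. The functions $\rho_n(k,\cdot,0)$ converge in $L^2+L^1$. By Corollary 4.2, $\log F_n(k,\cdot,t)$ converges in $L^2$, uniformly in $t$. By (4.5), so does $P_\kappa(p_n(k,\cdot,t)-k)$. Lemma 5.2 with $\Lambda=1$ and $\varepsilon=C\kappa^{-3/2}$ gives
$$\limsup_{n,n'\to\infty}\ \sup_{|t|\le\tau}\|P_\kappa(q_n(t)-q_{n'}(t))\|_\kappa\le C\kappa^{-3/2}\Delta,$$
with $C$ independent of $\kappa$ and $\kappa_0$.

On the frequencies $\kappa/2<|\xi|\le\kappa$ we have $\|\cdot\|_{\kappa_0}\le5\|\cdot\|_\kappa$. Sum over $\kappa\le M$, and then let $M\to\infty$ using (5.3). The result is $\Delta\le C\kappa_0^{-3/2}\Delta$, so $\Delta=0$ when $\kappa_0$ is large.

Thus the solutions converge in $C([-\tau,\tau];X)$ whenever their initial values converge in $X$. Since Schwartz pairs are dense in $X$, the solution map has a unique continuous extension. The group property passes to the limit. ∎

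**Theorem 5.5** *Let $q(t)$ be the solution with $q(0)\in X$, and let $F$ solve (4.2) for the evolved data (4.1) of $q(0)$, with $R$ sufficiently large.*

*(a) For each $t$, formula (4.5) holds for all large $k\in\Gamma$. With $f:=\exp\int^xp$, the potentials at time $t$ are*
$$u=-\lim_{\Gamma\ni k\to\infty}4k\,(p-k)\quad\text{in }L^2,\qquad v=k^4-\frac{f''''+(uf')'}f.\tag{5.4}$$

*(b) For each $k\ne0$ there is a linear bijection $U(t)$ from the solutions of (1.1) at time $0$ to those at time $t$, which is the limit of the flows (2.10) of Schwartz approximations. If $z$ is associated with $f$ as in (2.4), with $\kappa=1$, then*
$$(U(t)f)(x)=\sum_{j=0}^3e^{-8k_j^3t}z_j(x)+o(|z(x)|),\qquad x\to\pm\infty.\tag{5.5}$$

PROOF: Approximate $q(0)$ by Schwartz pairs. By Lemma 2.2, Corollary 4.2, and Theorem 5.4, every term in (4.5) converges as a distribution. The first formula in (5.4) follows from (2.9) by dominated convergence. The second is (1.1), since $f$ lies in $H^2_{\rm loc}$ and has no zeros.

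For (b), define the row $a$ by $a\Psi(k_j,x)=e^{-8k_j^3t}F(k_j,x,t)$, and set $(U(t)f)(x):=a\,y(x)$. By Theorems 4.1 and 4.3, this is the locally uniform limit of the corresponding solutions of (2.10). The fundamental matrices of (2.2) depend continuously on $q\in X$, so the limit solves (1.1) at time $t$. Reversing time gives the inverse map. Finally, $\Psi(k_j,x)\to e(k_j)$ and $F\to1$ as $|x|\to\infty$, which proves (5.5). ∎

## 6. A COMPARISON WITH REFERENCE [1]

In [1] the Jost solutions $\psi_\pm\sim e^{\pm ikx}$ and the exponential solutions $\phi_\pm\sim e^{\mp kx}$, normalized at $\pm\infty$, are considered for $0\le\arg k\le\pi/4$. The coefficients $T,A,R_\pm,B_\pm,C_\pm$ are read off from their asymptotics at the two ends of the line. Each of those asymptotic formulas is a combination of exponentials $e^{k_jx}$ of equal modulus, plus a smaller remainder.

Let $q(0)\in X$ and $k\ne0$. Suppose that such solutions exist at time $0$, and that the asymptotic formulas hold for the whole vector $y$, with $e^{k_jx}e(k_j)$ in place of $e^{k_jx}$. By (5.5), the functions
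$$e^{\mp8ik^3t}U(t)\psi_\pm,\qquad e^{\mp8k^3t}U(t)\phi_\pm$$
solve (1.1) at time $t$ and have asymptotics of the same form. The coefficients $T$ and $A$ are unchanged, while
$$R_\pm(t)=R_\pm(0)e^{\mp16ik^3t},\qquad B_\pm(t)=B_\pm(0)e^{\pm8(i-1)k^3t},\qquad C_\pm(t)=C_\pm(0)e^{\mp8(i-1)k^3t}.$$
These are the laws in Theorem 4.1 of [1]. Here they hold for all $t$, and nothing is assumed about the potentials at later times.

At a bound state, the same argument shows that the dependency constants $\gamma=\psi_+/\psi_-$ and $\eta=\phi_+/\phi_-$ evolve as
$$\gamma(t)=\gamma(0)e^{-16ik^3t},\qquad \eta(t)=\eta(0)e^{-16k^3t}.\tag{6.1}$$
This corrects (4.8) of [1], where both factors are given as $e^{-8(1+i)k^3t}$. That expression is the modulus of the factors in (6.1) on the ray $\arg k=\pi/4$, and it does not apply on the ray $\arg k=0$.

## 7. EXAMPLES

**Example 7.1** Let $u(x,0)=0$ and $v(x,0)=-\beta\delta(x)$, where $\beta>0$ and $\delta$ is the Dirac distribution. This pair lies in $X$, so it generates a global solution of (1.2). Its coefficients at $t=0$ are listed in Example 6.2 of [1]. By Section 6, at every later or earlier time,
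$$R_\pm(k,t)=\frac{i\beta\,e^{\mp16ik^3t}}{4k^3+(1-i)\beta},\qquad C_\pm(k,t)=-\frac{\beta\,e^{\mp8(i-1)k^3t}}{4k^3+\beta}.$$
The eigenvalue $-\beta^{4/3}/4$ persists, and its dependency constant is $\gamma(t)=e^{4(1+i)\beta t}$.

**Example 7.2** We show that for every $s<0$ and $\tau>0$, the Schwartz solution map is discontinuous at the origin as a map from $H^s\times H^{s-2}$ to $C([-\tau,\tau];H^s\times H^{s-2})$.

Take a real nonzero $g\in C_c^\infty$. Let $u_n$ solve the KdV equation (1.3) with $w=0$ and $u_n(x,0)=g(x)\cos nx$. Then $u_n$ and $v_n:=u_n^2/4+\partial_x^2u_n/2$ solve (1.2). The initial values of $u_n$ are bounded in $L^2$ and tend to zero in $H^{-1/2}$.

We use two known facts about KdV. First, for $-3/4<s_0\le0$, bounded sets of data in $H^{s_0}$ give solutions on a common time interval that are bounded in a Bourgain space $X^{s_0,b}$ with $b>1/2$ and depend continuously on the data [9]. Second, Airy waves with $L^2$ data satisfy $\||D|^{1/6}u\|_{L^6_{x,t}}\le C\|u(0)\|$ [8], and this bound transfers to $X^{0,b}$. Consequently there is $t_0\in(0,\tau]$ such that
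$$\sup_{0\le t\le t_0}\|u_n(t)\|_{H^{-1/2}}\to0,\qquad \big\||D|^{1/6}u_n\big\|_{L^6(\mathbb R\times[0,t_0])}\le C.$$

Splitting into low and high frequencies shows that $u_n\to0$ in $L^6(\mathbb R\times[0,t_0])$. Choose $t_n\in[0,t_0]$ with $\|u_n(t_n)\|_{L^6}\to0$. Interpolation with the conserved $L^2$ norm gives $u_n(t_n)\to0$ in $H^s$ and $u_n(t_n)^2\to0$ in $L^2$. Hence $(u_n(t_n),v_n(t_n))\to0$ in $H^s\times H^{s-2}$.

The solution with these data, evaluated at time $-t_n$, has second component $v_n(0)$. This converges in distributions to $g^2/8\ne0$. Thus Theorem 5.4 has no analog in $H^s\times H^{s-2}$ for any $s<0$, even locally in time.
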